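\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Prob}{Prob}

\title[Measure equivalence rigidity of hyperbolic groups]{Measure equivalence rigidity of hyperbolic groups without cut pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a hyperbolic group whose boundary is connected and has no cut pair. We construct a locally compact group $G$, in which $\Gamma$ is a uniform lattice up to a finite kernel, such that every group integrably measure equivalent to $\Gamma$ is a lattice in $G$ up to a finite kernel. When $\Gamma$ has property (T), no integrability is needed: every infinite hyperbolic Kazhdan group is measure equivalence rigid. In particular, two measure equivalent hyperbolic Kazhdan groups are quasi-isometric.
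\end{abstract}

\maketitle

\section{Introduction}

\textit{Measure equivalence} (ME) was proposed by Gromov \cite{Gr} as an abstraction of the relation between two lattices in one locally compact group. The rigidity problem asks for which groups this is the only source of examples. Furman proved that it is so for lattices in simple Lie groups of higher rank \cite{Fu1}. Free groups and surface groups are far from rigid, and the standard positive results in negative curvature assume that the coupling is integrable. Bader, Furman and Sauer proved $L^1$-ME rigidity for lattices in $\mathrm{SO}(n,1)$, $n\geq 3$, and for surface groups \cite{BFS1}. They also deduced $L^2$-ME rigidity for lattices in $\mathrm{Sp}(n,1)$ and $F_4^{-20}$ from \cite{FH}. For $\mathrm{PU}(n,1)$, see \cite{Sa}. In all these theorems the ambient Lie group is given in advance. For general hyperbolic groups, the known results concern invariance of properties, such as being virtually free \cite{Bo} or being hyperbolic \cite{DKLT}, under additional hypotheses.

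Das and Tessera \cite{DT} compared the following increasingly strong relations between two groups: being both quasi-isometric and ME, being integrably ME, being uniformly ME, and being uniform lattices in a common group. They showed, using central extensions of surface groups, that the first two differ. In this paper we prove that the last three coincide, up to finite kernels, for hyperbolic groups without cut pairs. For hyperbolic groups with property (T), all four coincide with plain measure equivalence. We begin with the definitions.

\subsection{Hyperbolic groups without cut pairs}
Following \cite{LKM}, we call a non-elementary hyperbolic group $\Gamma$ \textit{geometrically rigid} if $\partial\Gamma\setminus F$ is connected whenever $|F|\leq 2$. By \cite{Bow,Sw}, this holds if $\Gamma$ is one-ended, does not split over a two-ended subgroup, and is not virtually a surface group. Examples include fundamental groups of closed negatively curved manifolds of dimension at least $3$, groups whose boundary is a Sierpi\'nski carpet or a Menger curve, and random groups of density less than $1/2$ \cite{DGP}. Every infinite hyperbolic group with property (T) is geometrically rigid. Random groups of density between $1/3$ and $1/2$ are of this kind \cite{KK}.

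The kernel of the action of $\Gamma$ on $\partial\Gamma$ is its largest finite normal subgroup. When this kernel is trivial, all non-trivial conjugacy classes of $\Gamma$ are infinite, and we view $\Gamma$ as a discrete subgroup of the Polish group $\Homeo(\partial\Gamma)$.

\subsection{Couplings and integrability}
A \textit{$(\Gamma,\Lambda)$-coupling} is a standard $\sigma$-finite measure space $(\Omega,m)$ with commuting free measure-preserving actions of $\Gamma$ on the left and $\Lambda$ on the right, which have fundamental domains $X$ and $Y$, respectively, of finite positive measure. For $\omega\in\Omega$, define $f_\omega:\Lambda\to\Gamma$ and $g_\omega:\Gamma\to\Lambda$ by
$$\omega x\in f_\omega(x)X,\qquad y^{-1}\omega\in Yg_\omega(y)^{-1}.$$
Restricted to $\omega\in X$ and $\omega\in Y$, these are the usual cocycles, up to inversion. For finitely generated groups, the coupling is \textit{integrable} if $X$ and $Y$ can be chosen so that
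$$\int_X|f_\omega(x)|\,dm<\infty\quad\text{and}\quad\int_Y|g_\omega(y)|\,dm<\infty$$
for all $x,y$. It is \textit{uniform} if the integrands can be made bounded. We then say that the groups are IME, respectively UME. A group is UME to its quotient by a finite normal subgroup. A \textit{self-coupling} of $\Gamma$ is a $(\Gamma,\Gamma)$-coupling.

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a geometrically rigid hyperbolic group with no non-trivial finite normal subgroup. Among the closed subgroups of $\Homeo(\partial\Gamma)$ which contain $\Gamma$ cocompactly there is a largest one, $G$. It is locally compact, and the following hold.
\begin{enumerate}[(i)]
\item Every integrable self-coupling $\Omega$ of $\Gamma$ admits an essentially unique measurable map $\pi:\Omega\to G$ such that $\pi(\lambda\omega\gamma)=\lambda\pi(\omega)\gamma$ for all $\lambda,\gamma\in\Gamma$.
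\item Every finitely generated group which is IME to $\Gamma$ admits a homomorphism to $G$ with finite kernel whose image is a lattice.
\end{enumerate}
\end{thm}

In the language of \cite{BFS1}, assertion (i) says that $\Gamma$ is $1$-taut relative to $G$, which is the cocycle form of Mostow rigidity. Under property (T) the integrability assumption disappears.

\begin{thm}\label{thm:T}
Let $\Gamma$ be an infinite hyperbolic group with property (T) and no non-trivial finite normal subgroup, and let $G$ be as above. Then every self-coupling of $\Gamma$ is integrable. A countable group is ME to $\Gamma$ if and only if it admits a homomorphism to $G$ with finite kernel whose image is a lattice.
\end{thm}

\begin{cor}\label{cor:equiv}
Let $\Gamma$ and $\Lambda$ be hyperbolic groups, with $\Gamma$ geometrically rigid. The following are equivalent, and imply that $\Gamma$ and $\Lambda$ are quasi-isometric:
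\begin{enumerate}[(a)]
\item $\Gamma$ and $\Lambda$ are IME;
\item $\Gamma$ and $\Lambda$ are UME;
\item modulo finite normal subgroups, they are uniform lattices in one locally compact second countable group.
\end{enumerate}
If $\Gamma$ has property (T), these conditions are equivalent to measure equivalence.
\end{cor}

\begin{cor}\label{cor:QI}
Let $\Gamma$ be as in Theorem \ref{thm:main}, and not virtually a lattice in a rank one simple Lie group. Let $\Lambda$ be a countable group whose finite subgroups have bounded order. If $\Lambda$ is IME to $\Gamma$, or if $\Gamma$ has property (T) and $\Lambda$ is ME to $\Gamma$, then $\Lambda$ is a hyperbolic group quasi-isometric to $\Gamma$.
\end{cor}

The proof of Theorem \ref{thm:main} has two parts, which we now describe.

\subsection{A uniform bound for integrable cocycles}

\begin{thm}\label{thm:bound}
Let $\Gamma$ be as in Theorem \ref{thm:main}, with finite generating set $S$. There is a constant $E$ with the following property. If a self-coupling has a left fundamental domain with integrable cocycle, then it has one, $X$, such that
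$$\int_X|f_\omega(s)|\,dm\leq E\,m(X)\qquad\text{for all }s\in S.$$
\end{thm}

The closest earlier result is due to Lazarovich, Krishna and Mj \cite{LKM}, who bound the average distortion of commensurators of a residually finite, geometrically rigid hyperbolic group. Commensurators correspond to countable self-couplings. The idea of pulling back geodesics to singular patterns, with a bounded amount of singularity in each triangle, comes from Delzant \cite{De} and Lazarovich \cite{La}. We combine it with an averaging procedure and a linear coboundary inequality (Proposition \ref{prop:cob}), which is where the absence of cut pairs is used. A related consequence of this hypothesis, the exponential growth of coarsely separating sets, is proved in \cite{BGT}.

\subsection{From compactness to a locally compact group}
Self-couplings can be composed. By Theorem \ref{thm:bound}, their boundary values form a compact convex semigroup, so the averages of the powers of any element accumulate at an idempotent. On a compact group, idempotent probability measures are Haar measures of closed subgroups \cite{KI}. In the same spirit, we show that our idempotent yields the Haar measure of a locally compact group containing $\Gamma$ as a lattice. The boundary maps are not known to be continuous at that stage, and can be composed only almost everywhere. Once (i) is established, (ii) follows by Furman's reconstruction argument \cite{Fu1,BFS1}.

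\subsection{Organization}
Section \ref{sec:prelim} contains preliminaries. Theorem \ref{thm:bound} is proved in \S\ref{sec:bound}, and the locally compact group is constructed in \S\ref{sec:group}. Theorem \ref{thm:main} is deduced in \S\ref{sec:main}. Theorem \ref{thm:T} and the corollaries are proved in \S\ref{sec:T}. In \S\ref{sec:further} we comment on the hypotheses.

\section{Hyperbolic groups and couplings}\label{sec:prelim}

Until the proofs of the corollaries, $\Gamma$ is as in Theorem \ref{thm:main}, $Z=\partial\Gamma$ and $\overline\Gamma=\Gamma\cup Z$. We take a finite symmetric generating set $S\not\ni1$ so large that the complex $K$, obtained by filling the triangles of the Cayley graph, is simply connected. We write $d$ for the word metric and $(a|b)_x$ for the Gromov product, and fix $\delta$ such that $(a|c)_x\geq\min\{(a|b)_x,(b|c)_x\}-\delta$. We fix a visual metric $\rho$ on $\overline\Gamma$, so that
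$$\rho(a,b)\asymp e^{-\eps(a|b)_1}\qquad(a\neq b),$$
and an exponent $q>1$ with $e^{\eps q}>|S|$. Let $p_x^n$ be the law at time $n$ of the simple random walk started at $x$, and $P$ its Markov operator. Since $\Gamma$ is non-amenable, the norm $\theta$ of $P$ on $\ell^q(\Gamma)$ is less than $1$. Constants denoted by $C$ depend only on these data and on the parameters indicated.

\subsection{Three geometric lemmas}
Call a triple of points \textit{$t$-odd} if an odd number of its three mutual $\rho$-distances exceed $t$.

\begin{lem}\label{lem:sums}
For all $a,b,c\in\Gamma$ and $t_0>0$,
\begin{gather}
\sum_{\lambda\in\Gamma}\rho(\lambda a,\lambda b)^q\leq C\,d(a,b),\label{eq:pairs}\\
\sum_{\lambda\in\Gamma}\operatorname{Leb}\{t\geq t_0:(\lambda a,\lambda b,\lambda c)\text{ is $t$-odd}\}\leq C_{t_0}.\label{eq:triples}
\end{gather}
\end{lem}

\begin{proof}
For $a\neq b$ we have $\rho(\lambda a,\lambda b)\asymp e^{-\eps d(\lambda^{-1},[a,b])}$. At most $(d(a,b)+1)|S|^l$ points lie at distance $l$ from a geodesic $[a,b]$. This gives \eqref{eq:pairs}.

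Let $r_1\leq r_2\leq r_3$ be the mutual distances of $\lambda a,\lambda b,\lambda c$. The triple is $t$-odd exactly when $t<r_1$ or $r_2\leq t<r_3$. So the term indexed by $\lambda$ in \eqref{eq:triples} is at most $2r_1$. It vanishes unless $r_3>t_0$, which forces $\lambda^{-1}$ to lie within distance $C_{t_0}$ of a geodesic triangle on $a,b,c$. If $o$ is a center of this triangle, then $r_1\leq Ce^{-\eps d(\lambda^{-1},o)}$ by tree approximation. The neighborhood of the triangle has boundedly many points at each distance from $o$, and \eqref{eq:triples} follows.
\end{proof}

A point $x\in\Gamma$ is a \textit{$D$-center} of $V\subset\Gamma$ if $V$ contains three distinct points whose pairwise Gromov products at $x$ are at most $D$.

\begin{lem}\label{lem:centers}
A finite set $V\subset\Gamma$ has at most $C_D|V|$ $D$-centers.
\end{lem}

\begin{proof}
Enumerate $V=\{v_1,v_2,\dots\}$ so that, for $j\geq2$, the point $v_j$ maximizes the $\rho$-distance to $\{v_1,\dots,v_{j-1}\}$. Call this distance $r_j$.

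By tree approximation, a $D$-center $x$ lies within distance $C_D$ of a center of a triangle $(1,y,z)$, with $y\neq z$ in $V$. Put $r=\rho(y,z)$. Let $j$ be the first index such that every point of $V$ is at distance less than $r/4$ from $\{v_1,\dots,v_j\}$. Choose $a,b\leq j$ with $\rho(y,v_a)<r/4$ and $\rho(z,v_b)<r/4$. Then $a\neq b$, say $a<b$, and $r/4\leq r_b\leq\rho(v_a,v_b)\leq3r/2$. Also $(z|v_b)_1\geq(y|z)_1-C$. Hence $x$ is within distance $C_D$ of $[1,v_b]$, and $|x|$ is within $C_D$ of $\eps^{-1}\log(1/r_b)$. Each index $b$ therefore accounts for boundedly many $D$-centers.
\end{proof}

A \textit{median} of a finitely supported probability measure $\sigma$ on $\Gamma$ is a point $b\in\Gamma$ minimizing $\int d(b,a)\,d\sigma(a)$.

\begin{lem}\label{lem:median}
There is $t_0>0$ with the following property. If $b,b'$ are medians of $\sigma,\sigma'$, then at least $d(b,b')-C$ elements $\lambda\in\Gamma$ satisfy
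$$(\sigma\otimes\sigma')\{(a,a'):\rho(\lambda a,\lambda a')>2t_0\}\geq1/9.$$
\end{lem}

\begin{proof}
Fix an integer $L>4\delta$. We may assume $d(b,b')\geq L$. Let $v\in[b,b']$ be at distance $L$ from $b$. Since $d(v,a)-d(b,a)=L-2(a|v)_b$, the $\sigma$-mean of $(a|v)_b$ is at most $L/2$. With probability at least $1/3$ we thus have $(a|v)_b<3L/4$, and hence $(a|b')_b<L$. Likewise $(a'|b)_{b'}<L$ with $\sigma'$-probability at least $1/3$.

Take such $a,a'$, and let $x\in[b,b']$ be at distance at least $L+2\delta$ from both ends. Then $(a|b)_x\geq d(b,x)-(a|b')_b>2\delta$, and similarly $(a'|b')_x>2\delta$. As $(b|b')_x=0$, we get $(a|a')_x\leq2\delta$. Moreover $a\neq a'$, because $d(a,x)>2\delta$. So $\lambda=x^{-1}$ has the required property for a suitable constant $t_0$.
\end{proof}

\subsection{Forward and backward maps}
Let $\Omega$ be a self-coupling. A \textit{forward map}, respectively a \textit{backward map}, is a measurable family of maps $\Gamma\to\Gamma$ satisfying
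$$f_{\lambda\omega\gamma}(x)=\lambda f_\omega(\gamma x),\qquad\text{respectively}\qquad g_{\lambda\omega\gamma}(y)=\gamma^{-1}g_\omega(\lambda^{-1}y).$$
These correspond bijectively to fundamental domains, through $X=\{f_\omega(1)=1\}$ and $Y=\{g_\omega(1)=1\}$. Backward maps are the forward maps of the opposite coupling $\check\Omega$, in which the two actions are exchanged. For $h\geq0$ we have the mass transport identity
\begin{equation}\label{eq:mtp}
\int_X\sum_\lambda h(\lambda\omega)\,dm=\int_\Omega h\,dm=\int_Y\sum_\gamma h(\omega\gamma)\,dm.
\end{equation}
The \textit{energy} of a forward map is
$$\En(f)=\max_{s\in S}\frac1{m(X)}\int_X|f_\omega(s)|\,dm,$$
and similarly for backward maps. The measure on $\Gamma\backslash\Omega$ is right-invariant. So the mean over $X$ of $d(f_\omega(x),f_\omega(y))$ depends only on $x^{-1}y$, and is at most $\En(f)d(x,y)$.

The \textit{composition} $\Omega'*\Omega$ is the quotient of $\Omega'\times\Omega$ by $(\omega'\gamma,\omega)\sim(\omega',\gamma\omega)$. It has forward map $f'_{\omega'}\circ f_\omega$ and backward map $g_\omega\circ g'_{\omega'}$, with fundamental domains $X'\times X$ and $Y'\times Y$. By the last remark, $\En(f'\circ f)\leq\En(f')\En(f)$. Thus composition preserves integrability, also for couplings of different groups. We call $\Omega$ \textit{normalized} if $m(X)=m(Y)=1$. This condition is also preserved by composition.

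\subsection{Lattice envelopes}
We use the following special case of a theorem of Bader, Furman and Sauer.

\begin{thm}[{\cite[Theorems A and 1.4]{BFS2}}]\label{thm:env}
Let a non-elementary hyperbolic group $\Lambda$ be a lattice in a locally compact second countable group $H$. After passing to an open subgroup of finite index and dividing by a compact normal subgroup, $H$ becomes either totally disconnected or a rank one simple Lie group. The lattice is cocompact, unless this Lie group is $\mathrm{PSL}(2,\R)$ and $\Lambda$ is virtually free.
\end{thm}

The other cases listed in \cite{BFS2} are irreducible lattices of higher rank, real or $S$-arithmetic, and these are not hyperbolic. A non-uniform rank one lattice is virtually free or contains $\Z^2$.

If $\Gamma$ is a cocompact lattice in $H$, its action on $Z$ extends to a continuous homomorphism $H\to\Homeo(Z)$ \cite{Fu2}. The image is the product of the discrete group $\Gamma$ and a compact set, hence closed. A closed subgroup of $\Homeo(Z)$ containing $\Gamma$ cocompactly is locally compact, since it is locally homeomorphic to its quotient by $\Gamma$.

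\section{Coboundary expansion and the uniform bound}\label{sec:bound}

\subsection{A linear coboundary inequality}
For $A\subset\Gamma$, let $\nabla A$ be the set of edges with exactly one end in $A$. For a set $W$ of edges, let $\nabla W$ be the set of triangles of $K$ with an odd number of sides in $W$. Call $W$ \textit{minimal} if $|W\cap\nabla B|\leq\frac12|\nabla B|$ for every finite $B\subset\Gamma$. By non-amenability, $|B|\leq C|\nabla B|$ for finite $B$.

\begin{lem}\label{lem:three}
If $\nabla A$ is non-empty and minimal, then it accumulates at three or more points of $Z$.
\end{lem}

\begin{proof}
Suppose that its limit set lies in a two-point set $\Xi\subset Z$. The limit sets of $A$ and $\Gamma\setminus A$ are closed and cover $Z$. A point $\xi$ in both belongs to $\Xi$, because geodesics between points near $\xi$ stay near $\xi$. Since $Z\setminus\Xi$ is connected, we may assume, after replacing $A$ by its complement, that $A$ accumulates only on $\Xi$.

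For finite $B\subset A$, minimality says that at least half of the edges of $\nabla B$ join $B$ to $A\setminus B$. So the graph induced on $A$ satisfies a linear isoperimetric inequality. Apply it to the level sets of $|\psi|^q$ and use H\"older's inequality. For every $\psi:\Gamma\to\R$ whose restriction to $A$ has finite support, this gives
\begin{equation}\label{eq:sob}
\sum_{x\in A}|\psi(x)|^q\leq C\sum_{\text{edges }xy}|\psi(x)-\psi(y)|^q.
\end{equation}
Take $\psi_N(x)=\max\{0,1-N^{-1}|\log\rho(x,\Xi)|\}$, and put $t(x)=\max_{\xi\in\Xi}(x|\xi)_1$. For an edge $xy$ we have $\rho(x,y)\asymp e^{-\eps|x|}$ and $\rho(x,\Xi)\asymp\rho(y,\Xi)\asymp e^{-\eps t(x)}$. Therefore
$$|\psi_N(x)-\psi_N(y)|\leq CN^{-1}e^{-\eps(|x|-t(x))},$$
and the left side vanishes unless $t(x)\leq CN$. Up to a constant, $|x|-t(x)$ is the distance from $x$ to the point at time $t(x)$ on one of two rays from $1$ to $\Xi$. The right side of \eqref{eq:sob} is thus at most $CN^{1-q}\sum_l|S|^le^{-\eps ql}$, which tends to $0$. But $\psi_N\to1$ pointwise and $A\neq\emptyset$, a contradiction.
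\end{proof}

\begin{prop}\label{prop:cob}
For every finite set $W$ of edges there is a finite set $A\subset\Gamma$ such that $|W\triangle\nabla A|\leq C|\nabla W|$.
\end{prop}

The counting step below is a version of a lemma of Benjamini and Schramm \cite{BSc}, adapted to hyperbolic graphs by Hutchcroft \cite{Hu}.

\begin{proof}
Replacing $W$ by $W\triangle\nabla A$ does not change $\nabla W$. Choosing $A$ to minimize the cardinality, we may assume that $W$ is minimal. We must then show that $|W|\leq C|\nabla W|$.

Let $V$ be the set of ends of edges of $W$. Call $x$ a \textit{$(D,N)$-fork} if $V$ has three disjoint subsets of size $N$ such that $(y|z)_x\leq D$ whenever $y,z$ lie in different subsets. Keep each point of $V$ independently with probability $1/N$. A $(D,N)$-fork is a $D$-center of the resulting set with probability at least $(1-e^{-1})^3>1/4$. By Lemma \ref{lem:centers} there are at most $4C_D|V|/N$ such forks. For $D=1,2,\dots$ fix an integer $N_D\geq2^{D+3}C_D$. Then at least half of the points of $V$ are not $(D,N_D)$-forks for any $D$.

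It suffices to show that each of these points lies within a uniformly bounded distance of $\nabla W$. Suppose not. After translating, we get minimal sets $W_n$, each containing an edge at $1$, such that $\nabla W_n$ misses $B(1,n)$ and $1$ is not a $(D,N_D)$-fork of $W_n$ for any $D$. A subsequence converges pointwise to a non-empty minimal set $W_\infty$ with $\nabla W_\infty=\emptyset$. As $K$ is simply connected, $W_\infty=\nabla A$ for some $A\subset\Gamma$. By Lemma \ref{lem:three}, $W_\infty$ has three limit points. So there is $D$ such that $1$ is a $(D,N)$-fork of $W_\infty$ for all $N$. Then $1$ is a $(D,N_D)$-fork of $W_n$ for some $n$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}
The statement does not depend on the generating set. Scale $m$ so that $m(X)=1$, and let $f$ be a forward map of finite energy. Fix $k\geq1$. For $\omega\in X$ choose measurably a median $f'_\omega(1)$ of $(f_\omega)_*p_1^k$, and extend this choice to a forward map $f'$. Then $f'_\omega(x)$ is a median of $(f_\omega)_*p_x^k$ for all $\omega$ and $x$. We claim that
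\begin{equation}\label{eq:contract}
\En(f')\leq C_k+C\theta^{kq}\En(f).
\end{equation}
The theorem follows by choosing $k$ with $C\theta^{kq}\leq1/2$ and iterating finitely many times.

Fix $s\in S$, let $t_0$ be given by Lemma \ref{lem:median}, and put
$$U=\Big\{\omega\in\Omega:(p_1^k\otimes p_s^k)\{(y,z):\rho(f_\omega(y),f_\omega(z))>2t_0\}\geq1/9\Big\}.$$
By Lemma \ref{lem:median} and \eqref{eq:mtp},
\begin{equation}\label{eq:U}
\int_Xd(f'_\omega(1),f'_\omega(s))\,dm\leq C+m(U)=C+\int_Y\#\{x:\omega x\in U\}\,dm.
\end{equation}
For $t\in[t_0,2t_0]$, let $W=W_{\omega,t}$ be the set of edges $yz$ with $\rho(f_\omega(y),f_\omega(z))>t$. Let $O=O_{\omega,t}$ be the set of $x$ such that $B(x,k+1)$ contains a triple with $t$-odd image under $f_\omega$. By \eqref{eq:mtp} and Lemma \ref{lem:sums},
\begin{equation}\label{eq:WO}
\int_Y|W_{\omega,t}|\,dm\leq C\En(f),\qquad\frac1{t_0}\int_{t_0}^{2t_0}\!\!\int_Y|O_{\omega,t}|\,dm\,dt\leq C_k.
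\end{equation}
In particular $W$ is finite for almost every $(\omega,t)$. Fix such a pair, and let $A$ be given by Proposition \ref{prop:cob}. Since $|\nabla W|\leq C|O|$ and $|\nabla W|\leq C|W|$, we have
$$|W\triangle\nabla A|\leq C|O|,\qquad|A|\leq C|\nabla A|\leq C|W|.$$

Suppose that $x\notin O$ and that $B(x,k+1)$ contains no edge of $W\triangle\nabla A$. This excludes at most $C_k|O|$ points $x$. On pairs $(y,z)$ of points of this ball, the indicator of $\rho(f_\omega(y),f_\omega(z))>t$ is a cocycle modulo $2$. It agrees with $1_A(y)+1_A(z)$ on edges, hence on all pairs. If moreover $\omega x\in U$, it follows that
$$P^k1_A(x)+P^k1_A(xs)\geq1/9.$$
As $\|P^k1_A\|_q^q\leq\theta^{kq}|A|$, at most $18^q\theta^{kq}|A|$ points $x$ satisfy this inequality. Thus
$$\#\{x:\omega x\in U\}\leq C_k|O_{\omega,t}|+C\theta^{kq}|W_{\omega,t}|.$$
Averaging over $t$ and using \eqref{eq:U} and \eqref{eq:WO} gives \eqref{eq:contract}.\qed

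\section{Construction of a locally compact group}\label{sec:group}

The goal of this section is the following statement.

\begin{prop}\label{prop:group}
Every integrable self-coupling $\Omega$ admits a measurable map $\pi$, with $\pi(\lambda\omega\gamma)=\lambda\pi(\omega)\gamma$, into a closed subgroup of $\Homeo(Z)$ containing $\Gamma$ cocompactly.
\end{prop}

\subsection{Boundary values}
For a map $f:\Gamma\to\Gamma$, define $\partial f\in\Prob(\overline\Gamma)^\Gamma$ by
$$\partial f(x)=\lim_{N\to\infty}\frac1N\sum_{n<N}f_*p_x^n,$$
whenever these limits exist. The space $\Prob(Z)^\Gamma$ carries two commuting actions, $(\lambda\Phi\gamma)(x)=\lambda_*\Phi(\gamma x)$. Let $\M$ be the set of $\Phi$ which have trivial left stabilizer and whose values are all non-atomic. Since $\Gamma$ is a convergence group on $Z$, the left action is proper on the locally compact set where $\Phi(1)$ has no atom of mass $\geq1/2$. As $\M$ is an invariant $G_\delta$ subset of this set, $\X=\Gamma\backslash\M$ is a Polish space, and the left action on $\M$ has a Borel fundamental domain.

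\begin{lem}\label{lem:bv}
Let $\Omega$ be a self-coupling with $m(X)=1$, and let $f$ be a forward map of finite energy. Then $\Phi_\omega=\partial f_\omega$ exists almost everywhere, and $\Phi_{\lambda\omega\gamma}=\lambda\Phi_\omega\gamma$. Moreover:
\begin{enumerate}[(a)]
\item the $1$-Wasserstein distance between $(f_\omega)_*p_x^n$ and $\Phi_\omega(x)$ has mean at most $C\theta^n\En(f)^{1/q}$ over $X$;
\item every forward map $f'$ on $\Omega$, of finite energy or not, satisfies $\partial f'_\omega=\Phi_\omega$ almost everywhere;
\item $\Phi_\omega\in\M$ almost everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\omega\in X$ at random, and let $(w_n)$ be an independent simple random walk started at $x$. Through the right action, $P$ acts on $L^q(\Omega)$ with norm $\theta$. The function $h(\omega)=|S|^{-1}\sum_s\rho(f_\omega(1),f_\omega(s))$ satisfies $\|h\|_q^q\leq C\En(f)$, by \eqref{eq:pairs} and \eqref{eq:mtp}. Hence
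$$\EE\,\rho(f_\omega(w_n),f_\omega(w_{n+1}))=\int_{Xx}P^nh\,dm\leq C\theta^n\En(f)^{1/q}.$$
So $f_\omega(w_n)$ converges almost surely to a point $\xi$, and
\begin{equation}\label{eq:rate}
\EE\,\rho(f_\omega(w_n),\xi)\leq C\theta^n\En(f)^{1/q}.
\end{equation}
The probability that $f_\omega(w_n)=\lambda$ is $\int_{Xx}P^n1_{\lambda X}\,dm\leq\theta^n$, so $\xi\in Z$. Thus $\Phi_\omega(x)$ exists and is the law of $\xi$ given $\omega$. Equivariance is clear, and (a) follows from \eqref{eq:rate}.

(b) The sequence $d(f_\omega(w_n),f'_\omega(w_n))$ is stationary, being a function of $\Gamma\omega w_n$. By Birkhoff's theorem, the density of the times at which it exceeds $r$ tends almost surely to $0$ as $r\to\infty$. So the empirical measures of $f'_\omega(w_n)$ converge to $\delta_\xi$. Now integrate over the walk.

(c) Take $x=1$, and let $(w'_n)$ be a second independent walk, with limit $\xi'$. The sequence $a_n=\EE|f_\omega(w_n)|$ is subadditive. Since $w_n^{-1}w'_n$ has the law of $w_{2n}$,
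$$\EE\,(f_\omega(w_n)|f_\omega(w'_n))_1=a_n-a_{2n}/2=o(n).$$
On the event $\xi=\xi'$, this Gromov product grows at least linearly, by \eqref{eq:rate} and the Borel--Cantelli lemma. By Fatou's lemma this event is null. So $\Phi_\omega(1)$ is non-atomic, and by equivariance so is each $\Phi_\omega(x)$.

The left stabilizer of $\Phi_\omega$ is therefore finite. It depends only on $\omega\Gamma$, and its distribution is a conjugation-invariant finite measure on the countable set of finite subgroups. A subgroup of positive mass has finitely many conjugates, so it is trivial.
\end{proof}

Fix a Borel fundamental domain $\mathcal F$ for the left action on $\M$, and define $F_\Phi:\Gamma\to\Gamma$ by $\Phi x\in F_\Phi(x)\mathcal F$. Then $F_{\lambda\Phi\gamma}(x)=\lambda F_\Phi(\gamma x)$. Put
$$\Psi*\Phi=\partial(F_\Psi\circ F_\Phi)$$
whenever the right side exists and lies in $\M$. This partially defined Borel operation satisfies
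\begin{equation}\label{eq:equiv}
(\lambda\Psi)*(\Phi\gamma)=\lambda(\Psi*\Phi)\gamma,\qquad(\Psi\gamma)*\Phi=\Psi*(\gamma\Phi).
\end{equation}

\begin{lem}\label{lem:comp}
Let $\Omega',\Omega$ be integrable self-couplings, and let $g$ be a backward map on $\Omega$. For almost every $(\omega',\omega)$, the product $\Phi_{\omega'}*\Phi_\omega$ is defined and equals the boundary value of $\Omega'*\Omega$ at $[\omega',\omega]$. Moreover,
\begin{equation}\label{eq:decode}
\Phi_{\omega'}=\partial\big(F_{\Phi_{\omega'}*\Phi_\omega}\circ g_\omega\big).
\end{equation}
\end{lem}

\begin{proof}
The family $F_{\Phi_{\omega'}}\circ F_{\Phi_\omega}$ is a forward map on the integrable coupling $\Omega'*\Omega$. So the first assertion follows from Lemma \ref{lem:bv}.

Next, make $\Omega'\times(\Omega/\Gamma)$ into a self-coupling by setting $\lambda(\omega',\omega\Gamma)\gamma=(\lambda\omega'\gamma,\gamma^{-1}\omega\Gamma)$. A forward map of finite energy on $\Omega'$ is also one on this coupling, with boundary value $\Phi_{\omega'}$. By \eqref{eq:equiv}, the map $F_{\Phi_{\omega'}*\Phi_\omega}\circ g_\omega$ depends only on $(\omega',\omega\Gamma)$ and is another forward map. Lemma \ref{lem:bv}(b) gives \eqref{eq:decode}.
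\end{proof}

In particular, $*$ is associative almost everywhere on the product of three integrable self-couplings.

\subsection{A compact semigroup}
To take limits of couplings, we must prevent the two fundamental domains from drifting apart.

\begin{lem}\label{lem:tight}
For all $E,\tau>0$ there is $\ell$ with the following property. If a normalized self-coupling has forward and backward maps $f,g$ of energy at most $E$, then
$$m\{\omega\in Y:|f_\omega(1)|>\ell\}\leq\tau,\qquad m\{\omega\in X:|g_\omega(1)|>\ell\}\leq\tau.$$
\end{lem}

\begin{proof}
By symmetry it suffices to prove the first inequality. Fix $N\geq\max\{3,9/\tau\}$. Using powers of independent elements of infinite order, choose $y_1,\dots,y_N\in\Gamma$ and $2N$ disjoint closed sets $U_i^\pm\subset\overline\Gamma$ with $y_i(\overline\Gamma\setminus U_i^-)\subset U_i^+$. Let $D$ bound the Gromov products at $1$ between points of different sets $U_i^+$.

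Choose $\omega\in Y$ at random. The map $h_\omega=f_\omega\circ g_\omega$ depends only on $\omega\Gamma$, and $y^{-1}h_\omega(y)=h_{y^{-1}\omega}(1)$. So the law $\sigma$ of $y^{-1}h_\omega(y)$ does not depend on $y$. There are three indices $i$ for which the numbers $\sigma(U_i^-)$ sum to at most $3/N$. With probability at least $1-\tau/3$, we have $h_\omega(y_i)\in U_i^+$ for all three. By Markov's inequality, with probability at least $1-\tau/3$ all the points $g_\omega(y_i)$ lie in a ball $B$ about $1$ whose radius depends only on $E,\tau$. Thus $m(Y\setminus T)\leq2\tau/3$, where
$$T=\{\omega\in\Omega:1\text{ is a $D$-center of }f_\omega(B)\}.$$
Let $T_r\subset T$ be the part where $f_\omega(B)$ has diameter greater than $r$. By \eqref{eq:mtp} and Lemma \ref{lem:centers},
$$m(T_r)\leq C_D|B|\;m\{\omega\in X:\operatorname{diam}f_\omega(B)>r\}.$$
This is at most $\tau/3$ for some $r$ depending only on $E,\tau$. On $T\setminus T_r$ we have $|f_\omega(1)|\leq D+2r$.
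\end{proof}

A normalized integrable self-coupling defines a probability measure $\mu$ on $\X$, namely the law of $\Gamma\Phi_\omega$ for $\omega\in X$. This measure is invariant under the right action of $\Gamma$. Its left-invariant lift $\tilde\mu$ to $\M$ is the image of $m$ under $\omega\mapsto\Phi_\omega$. Let $\cS\subset\Prob(\X)$ be the set of these measures. Taking disjoint unions shows that $\cS$ is convex.

By Lemma \ref{lem:comp}, composition of couplings induces an associative product on $\cS$, affine in each variable. Explicitly, $\mu'*\mu$ is the law of $\Gamma(\Psi*\Phi)$, where $\Gamma\Psi$ and $\Gamma\Phi$ are independent with laws $\mu'$ and $\mu$. By \eqref{eq:equiv} and the right invariance of $\mu'$, the choice of the representative $\Phi$ does not matter.

\begin{prop}\label{prop:compact}
The set $\cS$ is compact for the weak topology, and the product on $\cS$ is jointly continuous.
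\end{prop}

\begin{proof}
Let $\mu_n\in\cS$. By Theorem \ref{thm:bound} and Lemma \ref{lem:bv}(b), $\mu_n$ comes from a coupling with forward and backward maps of energy at most $E$. As in Monod's notion of randomorphism \cite{Mo}, we push its measure forward by $\omega\mapsto(f_\omega,g_\omega)$. This gives a measure $m_n$ on $\Gamma^\Gamma\times\Gamma^\Gamma$, invariant under two commuting free actions. Their fundamental domains $X=\{f(1)=1\}$ and $Y=\{g(1)=1\}$ have measure $1$.

The probability measures $m_n|_X$ are tight. Indeed, each coordinate $f(x)$ is tight by the energy bound, and $g(1)$ is tight by Lemma \ref{lem:tight}. Each set $\{g(1)=\gamma\}$ is a right translate of $Y$, so on it $g(y)$ is tight by the energy bound. By symmetry, the measures $m_n|_Y$ are tight too.

Pass to a subsequence along which both converge. Let $m$ be the left-invariant extension of $\lim m_n|_X$. Every cylinder set prescribing at least one value of $f$ or $g$ lies in a translate of $X$ or $Y$. By tightness of the coordinate $f(1)$ on this translate, its $m_n$-measure tends to its $m$-measure. Hence $m$ is invariant under both actions and $m(X)=m(Y)=1$. By Fatou's lemma both energies are at most $E$. So $m$ defines an element $\mu\in\cS$.

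The measure $f_*p_x^k$ depends on finitely many coordinates of $f$. By Lemma \ref{lem:bv}(a), it approximates $\partial f(x)$ in probability, uniformly in $n$. So the laws of $\partial f$ converge in $\Prob(\overline\Gamma)^\Gamma$. These laws and their limit are carried by $\M$, so $\mu_n\to\mu$.

Given two convergent sequences in $\cS$, apply this argument to both. The independent compositions $f'_n\circ f_n$ converge in law and have energy at most $E^2$. By the same approximation, their boundary values converge in law. Since this applies to every subsequence, the product is continuous.
\end{proof}

\subsection{Proof of Proposition \ref{prop:group}}
Replacing $\Omega$ by $\Omega\sqcup\check\Omega$ and rescaling, we may assume that $\Omega$ is normalized. Let $\mu_0\in\cS$ be the associated measure, and let $\mu$ be a limit point of $\frac1N\sum_{n=1}^N\mu_0^{*n}$. By Proposition \ref{prop:compact}, $\mu*\mu_0=\mu_0*\mu=\mu$, and hence $\mu*\mu=\mu$. With $\eta=(\mu+\mu_0)/2$ we have
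\begin{equation}\label{eq:idem}
\mu*\eta=\eta*\mu=\mu.
\end{equation}
For $\tilde\eta$-almost every $\Phi$, the map $R_\Phi:\Psi\mapsto\Psi*\Phi$ is defined on a left-invariant $\tilde\mu$-conull Borel set. By \eqref{eq:decode} it is injective on such a set. It commutes with the left action, so it induces an essentially injective map on $(\X,\mu)$, also denoted by $R_\Phi$.

\begin{lem}\label{lem:inv}
For $\tilde\eta$-almost every $\Phi$, the map $R_\Phi$ is a measure-preserving automorphism of $(\M,\tilde\mu)$.
\end{lem}

\begin{proof}
Let $\mu_\Phi=(R_\Phi)_*\mu\in\Prob(\X)$. It depends only on $\Gamma\Phi$. Let $\Gamma\Phi'$ and $\Gamma\Phi$ be independent, with laws $\eta$ and $\mu$, and take representatives in $\mathcal F$. By associativity and \eqref{eq:idem},
\begin{equation}\label{eq:mart}
\mu_{\Phi'*\Phi}=(R_\Phi)_*\mu_{\Phi'},\qquad\EE\,\mu_{\Phi'}=\mu.
\end{equation}
So for a Borel set $B\subset\X$, the conditional expectation of $\mu_{\Phi'*\Phi}(B)$ given $\Phi$ is $\mu_\Phi(B)$. These two random variables have the same law, because $\eta*\mu=\mu$. They thus have the same $L^2$-norm, and so they are equal almost surely. Using a countable generating algebra, we obtain
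$$(R_\Phi)_*\mu_{\Phi'}=(R_\Phi)_*\mu\qquad\text{almost surely.}$$
Fix a typical $\Phi$, and a $\mu$-conull Borel set on which $R_\Phi$ is injective. By the second identity in \eqref{eq:mart}, this set is $\mu_{\Phi'}$-conull for almost every $\Phi'$. We may therefore cancel $R_\Phi$, which gives $\mu_{\Phi'}=\mu$.

Hence $R_{\Phi'}$ is an automorphism of $(\X,\mu)$. Since the left action on $\M$ is free and commutes with $R_{\Phi'}$, it is also an automorphism of $(\M,\tilde\mu)$.
\end{proof}

Let $\mathcal G$ be the group of measure-preserving automorphisms of $(\M,\tilde\mu)$, acting on the right. It is a Polish group for the strong operator topology on $L^2(\tilde\mu)$. Right translations give a homomorphism $\Gamma\to\mathcal G$. The corresponding unitary representation embeds in $L^2$ of a coupling, so its coefficients vanish at infinity. The homomorphism therefore has discrete image and finite, hence trivial, kernel.

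By \eqref{eq:equiv} and associativity, the measurable map $\Phi\mapsto R_\Phi\in\mathcal G$ satisfies
\begin{equation}\label{eq:R}
R_{\lambda\Phi\gamma}=\lambda R_\Phi\gamma,\qquad R_{\Psi*\Phi}=R_\Psi R_\Phi
\end{equation}
for $\tilde\mu\otimes\tilde\eta$-almost every $(\Psi,\Phi)$. Let $\kappa\in\Prob(\Gamma\backslash\mathcal G)$ be the image of $\mu$ under $\Gamma\Psi\mapsto\Gamma R_\Psi$. Let $H<\mathcal G$ be the stabilizer of $\kappa$. It is a closed subgroup containing $\Gamma$. By \eqref{eq:R} and Lemma \ref{lem:inv}, $R_\Phi\in H$ for $\tilde\eta$-almost every $\Phi$. In particular, $\kappa$ is carried by $\Gamma\backslash H$.

The lift of $\kappa$ is a non-zero, locally finite, right-invariant Borel measure on the Polish group $H$. Weil's classical argument now shows that $H$ is locally compact. Indeed, take a compact set $A$ of positive measure, and an open set containing $A$ of less than twice its measure. For $h$ near the identity, $Ah$ lies in this open set and therefore meets $A$. So $A^{-1}A$ is a compact neighborhood of the identity.

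Thus $\Gamma$ is a lattice in $H$. It is one-ended, hence cocompact by Theorem \ref{thm:env}. Since $\mu_0\leq2\eta$, the map $\omega\mapsto R_{\Phi_\omega}\in H$ is defined almost everywhere on $\Omega$. We obtain $\pi$ by composing it with the homomorphism $H\to\Homeo(Z)$.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We need the following well-known fact, called the strong ICC property in \cite{BFS1}.

\begin{lem}\label{lem:icc}
A finite measure on $\Homeo(Z)$ which is invariant under conjugation by $\Gamma$ is carried by the identity.
\end{lem}

\begin{proof}
Let $\gamma\in\Gamma$ have infinite order, with attracting and repelling points $\gamma^\pm$. By Poincar\'e recurrence, almost every $h$ is a limit point of $\gamma^{-n}h\gamma^n$ as $n\to+\infty$. If $h\gamma^+\neq\gamma^+$, then $\gamma^{-n}h\gamma^n\xi\to\gamma^-$ for all $\xi\neq\gamma^-$, contradicting the injectivity of $h$. So almost every $h$ fixes all the points $\gamma^+$, and these are dense in $Z$.
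\end{proof}

\subsection{The group $G$}
If $\pi,\pi':\Omega\to\Homeo(Z)$ are equivariant, then $\pi(\omega)\pi'(\omega)^{-1}$ is defined on $\Omega/\Gamma$ and has conjugation-invariant law. So $\pi=\pi'$ by Lemma \ref{lem:icc}. Each integrable self-coupling thus has a unique equivariant map $\pi$ to $\Homeo(Z)$.

Fix a countable base of $\Homeo(Z)$. Call a basic open set $B$ \textit{charged} if $m(\pi^{-1}B)>0$ for some integrable self-coupling. For each charged set choose such a coupling, which we may take to be normalized. A countable convex combination of these couplings, with positive weights, is integrable by Theorem \ref{thm:bound}. Let $G$ be the closed subgroup which Proposition \ref{prop:group} provides for it. Then $G$ meets every charged set, so its complement is a countable union of sets which are not charged. Hence $\pi$ takes its values in $G$ for every integrable self-coupling. This proves (i).

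A closed subgroup $G'<\Homeo(Z)$ containing $\Gamma$ cocompactly is a uniform self-coupling for its Haar measure, and the inclusion is equivariant. So almost every element of $G'$ lies in $G$. Since $G$ is closed, $G'\subset G$.

\subsection{Reconstruction}
If $\Sigma$ is an integrable $(\Gamma,\Lambda)$-coupling, then $\Sigma*\check\Sigma$ is an integrable self-coupling of $\Gamma$. So (ii) follows from the next lemma, which is Furman's argument \cite{Fu1,BFS1}.

\begin{lem}\label{lem:recon}
Let $\Lambda$ be a countable group, and let $\Sigma$ be a $(\Gamma,\Lambda)$-coupling such that $\Sigma*\check\Sigma$ is integrable. Then there is a homomorphism $\varphi:\Lambda\to G$ with finite kernel whose image is a lattice.
\end{lem}

\begin{proof}
By (i) there is a map $\pi:\Sigma^2\to G$ with
$$\pi(\gamma u\lambda,\gamma'v\lambda)=\gamma\pi(u,v)\gamma'^{-1}\qquad(\gamma,\gamma'\in\Gamma,\ \lambda\in\Lambda).$$
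The map $\pi(u,v)\pi(v,w)\pi(u,w)^{-1}$ is invariant under the diagonal action of $\Lambda$ and under the actions of $\Gamma$ on $v$ and on $w$. It thus descends to a space of finite measure, and the action of $\Gamma$ on $u$ conjugates it. By Lemma \ref{lem:icc} it is trivial.

Fix a typical $w$ and put $\psi(u)=\pi(u,w)$. Then $\pi(u,v)=\psi(u)\psi(v)^{-1}$. By $\Lambda$-invariance, $\psi(u)^{-1}\psi(u\lambda)$ is almost everywhere equal to a constant $\varphi(\lambda)$. So $\varphi$ is a homomorphism and
$$\psi(\gamma u\lambda)=\gamma\psi(u)\varphi(\lambda).$$

For compact $A\subset G$ we have $m(\psi^{-1}A)\leq m(X)\,|\Gamma\cap AA^{-1}|<\infty$. Choose $Y_0\subset Y$ of positive measure such that $\psi(Y_0)$ lies in a compact set $A_0$. The sets $Y_0\lambda$ with $\varphi(\lambda)\in A$ are disjoint and lie in $\psi^{-1}(A_0A)$, so there are finitely many of them. Hence $\varphi$ has finite kernel and discrete image.

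Finally, $\psi$ pushes the measure of $\Sigma/\Lambda$ to a finite $\Gamma$-invariant measure on $G/\varphi(\Lambda)$. Averaging its translates over $G/\Gamma$ gives a finite $G$-invariant measure.
\end{proof}

\section{Property (T) and automatic integrability}\label{sec:T}

In \S\ref{sec:pfT} we assume that $\Gamma$ has property (T). We use Delorme's theorem that $H^1(\Gamma,\cdot)$ vanishes for all unitary representations.

We also use Mineyev's bicombing \cite[Theorem 10]{Mi}. It assigns to $a,b\in\Gamma$, equivariantly, a $1$-chain $Q(a,b)=-Q(b,a)$ in the Cayley graph with boundary $b-a$. This chain is supported in a uniformly bounded neighborhood of $[a,b]$, and
$$\|Q(a,b)+Q(b,c)+Q(c,a)\|_1\leq T$$
for a constant $T$. Let $V$ be the Hilbert space of square-summable $1$-chains. The chain $Q(a,b)$ has $\ell^1$-norm at least $d(a,b)$, and support of size at most $Cd(a,b)$. By Cauchy--Schwarz,
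\begin{equation}\label{eq:lower}
d(a,b)\leq C\|Q(a,b)\|_V^2.
\end{equation}

\subsection{Proof of Theorem \ref{thm:T}}\label{sec:pfT}
Let $\Omega$ be any self-coupling, with $m(X)=1$ and forward map $f$. Let $\cH^0$ be the space of measurable maps $\xi:\Omega\to V$ with $\xi(\lambda\omega)=\lambda\xi(\omega)$. Let $\cH\subset\cH^0$ be the Hilbert space of those which are square-integrable on $X$. The group acts on both by $(\gamma\xi)(\omega)=\xi(\omega\gamma)$.

We work with $\Gamma$-equivariant cochains on $K$, and denote the coboundary by $\nabla$. As $K$ has finitely many orbits of cells, those with values in $\cH$ form Hilbert spaces. As $K$ is simply connected, equivariant $1$-cocycles correspond to $1$-cocycles of $\Gamma$. The formula
$$c(x,y)(\omega)=Q(f_\omega(x),f_\omega(y))$$
defines a $1$-cochain with values in $\cH^0$. Its coboundary is pointwise bounded by $T$, so it has values in $\cH$.

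\begin{lem}\label{lem:closed}
There is a $1$-cochain $c'$ with values in $\cH$ such that $\nabla c'=\nabla c$.
\end{lem}

\begin{proof}
On $\cH$-valued $1$-cochains, $\nabla$ has closed range. This consequence of property (T) is known, see \cite{BSa}. Otherwise there would be unit cochains, orthogonal to all cocycles, whose coboundaries tend to $0$. Their ultralimit would be a non-zero cocycle for the ultrapower representation, orthogonal to all coboundaries. This contradicts Delorme's theorem.

It remains to approximate $\nabla c$ by coboundaries of $\cH$-valued cochains. We may complexify. The finite von Neumann algebra $\mathcal N=L^\infty(\Gamma\backslash\Omega)\rtimes\Gamma$ acts on $L^2(\Omega)$. This module is the direct sum of the modules $L^2((Y\cap\lambda X)\Gamma)$, which have dimensions $m(Y\cap\lambda X)$. So it has dimension $m(Y)<\infty$. Evaluation on the edges at $1$ identifies $\cH$ with a closed submodule of $L^2(\Omega)^S$. Hence $\dim_{\mathcal N}\cH<\infty$.

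Let $c_n(x,y)$ be $c(x,y)$ multiplied by the indicator of $d(f_\omega(x),f_\omega(y))\leq n$. It has values in $\cH$. For each triangle $\Delta$, the vector $(\nabla c-\nabla c_n)(\Delta)\in\cH$ is supported over a subset of $\Gamma\backslash\Omega$ whose measure tends to $0$. The submodule it generates has dimension at most this measure.

Let $e_n$ be the projection onto the closed submodule generated by all these vectors. There are finitely many orbits of triangles, so $\dim_{\mathcal N}e_n\cH\to0$. The dimension is given by a finite faithful normal trace on the commutant of $\mathcal N$, so $e_n\to0$ strongly. Since $e_n$ commutes with $\Gamma$,
$$\nabla\big((1-e_n)c_n\big)=(1-e_n)\nabla c\longrightarrow\nabla c.\qedhere$$
\end{proof}

The next lemma is a form of the fixed point property for Kazhdan groupoids \cite{AD}. We include a proof because $\Omega$ need not be ergodic.

\begin{lem}\label{lem:H1}
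$H^1(\Gamma,\cH^0)=0$.
\end{lem}

\begin{proof}
Let $z$ be a cocycle. We seek a fixed point of the affine action $\xi\mapsto\gamma\xi+z(\gamma)$. For $t>0$, let $k_t:V\to V_t$ be a map to a Hilbert space, with total image, such that $\langle k_tu,k_tv\rangle=e^{-t\|u-v\|^2}$. Isometries of $V$ induce unitaries of $V_t$. So the affine action induces a unitary representation of $\Gamma$ on the left-equivariant maps $\Omega\to V_t$ which are square-integrable on $X$.

By dominated convergence, the constant section $k_t(0)$ becomes almost invariant as $t\to0$. By property (T) it is then close to an invariant section $\zeta$. The set where $\zeta\neq0$ is invariant, and its measure in $\Gamma\backslash\Omega$ is close to $1$. For $\omega$ in this set, the function $u\mapsto|\langle\zeta(\omega),k_tu\rangle|$ is not identically zero, and tends to $0$ as $\|u\|\to\infty$. The set where it exceeds half its supremum is therefore non-empty and bounded. The circumcenters of these sets define a fixed point over $\{\zeta\neq0\}$. Letting $t\to0$ and patching gives a fixed point over all of $\Omega$.
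\end{proof}

Apply Lemma \ref{lem:H1} to $c-c'$. We get $b\in\cH^0$ such that, for $s\in S$,
$$Q(f_\omega(1),f_\omega(s))=c'(1,s)(\omega)+b(\omega s)-b(\omega).$$
For $v\in\Gamma$ put $u_\omega(v)=Q(v,f_\omega(1))-b(\omega)$. Then
\begin{gather}
\|u_{\omega s}(v)-u_\omega(v)\|\leq\|c'(1,s)(\omega)\|+T,\label{eq:u1}\\
\|Q(v,v')\|\leq\|u_\omega(v)\|+\|u_\omega(v')\|+T.\label{eq:u2}
\end{gather}
The function $\beta(\omega)=\inf_v\|u_\omega(v)\|$ is left-invariant. Choose a forward map $f'$ with $\|u_\omega(f'_\omega(1))\|\leq\beta(\omega)+1$. By \eqref{eq:lower}, \eqref{eq:u1} and \eqref{eq:u2},
\begin{equation}\label{eq:final}
d(f'_\omega(1),f'_\omega(s))\leq C\big(1+\beta(\omega)+\beta(\omega s)+\|c'(1,s)(\omega)\|\big)^2.
\end{equation}

By \eqref{eq:u1}, the cocycle $\gamma\mapsto\gamma\beta-\beta$ takes values in $L^2(\Gamma\backslash\Omega)$. By Delorme's theorem, $\beta=\beta_0+\beta_1$, with $\beta_0\in L^2$ and $\beta_1$ invariant. Partition $\Omega$ into the subcouplings $\{j\leq|\beta_1|<j+1\}$. By \eqref{eq:final}, $f'$ has finite energy on each of them. By Theorem \ref{thm:bound}, each has a forward map of energy at most $E$, and hence so does $\Omega$. The same argument applies to $\check\Omega$, so $\Omega$ is integrable.

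Lemma \ref{lem:recon} now applies to every countable group ME to $\Gamma$. Conversely, an extension of a lattice of $G$ by a finite kernel is ME to $\Gamma$.\qed

\subsection{Proofs of the corollaries}
We may divide $\Gamma$ by its largest finite normal subgroup.

In Corollary \ref{cor:equiv}, the implications (c)$\Rightarrow$(b)$\Rightarrow$(a) are clear, and (c) implies quasi-isometry. Assume (a), or assume that $\Gamma$ has property (T) and is ME to $\Lambda$. By Theorems \ref{thm:main} and \ref{thm:T}, a quotient of $\Lambda$ by a finite normal subgroup is a lattice in $G$. It is hyperbolic and non-amenable. By Theorem \ref{thm:env} it is cocompact, since in the exceptional case $\partial\Gamma$ would be a circle. This gives (c).

In Corollary \ref{cor:QI}, we again obtain a lattice $\overline\Lambda<G$ which is a quotient of $\Lambda$ by a finite normal subgroup. Its finite subgroups have order at most some $N$. By Theorem \ref{thm:env} applied to $\Gamma$, the group $G$ has a compact open subgroup $U$. Each $U$-orbit in $G/\overline\Lambda$ has measure at least $1/N$ times that of $U$, so there are finitely many orbits. Thus $\overline\Lambda$ is cocompact. Hence $\Lambda$ is finitely generated and quasi-isometric to $\Gamma$.\qed

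\section{Further remarks}\label{sec:further}

\subsection{Cut pairs}
The conclusion of Theorem \ref{thm:main}(i) fails for every non-elementary hyperbolic group, acting faithfully on its boundary, with infinite outer automorphism group. Indeed, if $h$ is the boundary homeomorphism of an automorphism, then $h\Gamma$ is a uniform self-coupling, so (i) and Lemma \ref{lem:icc} would give $h\in G$. The normalizer of $\Gamma$ in $G$ is closed and countable, hence discrete, and so it contains $\Gamma$ with finite index. This rules out free groups, surface groups, and groups with a Dehn twist of infinite order in $\operatorname{Out}(\Gamma)$.

\subsection{Two questions}
We do not know whether the integrability assumption can be dropped for all geometrically rigid hyperbolic groups. By Lemma \ref{lem:recon}, it would suffice to show that all their self-couplings are integrable. Nor do we know whether IME hyperbolic groups with cut pairs must be quasi-isometric.

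\end{document}
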